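\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mdframed,palatino}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\Zb}{\bar Z}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\re}{Re}

\title{\huge Approximating the Dynamics of a Random SYK Hamiltonian Past the Scrambling Time}
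\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A quantum computer can evolve the Sachdev--Ye--Kitaev (SYK) Hamiltonian in polynomial time. The static observables of this model were recently shown to be classically easy at every fixed temperature. Does an exponential quantum advantage survive in its dynamics, once the system has had time to scramble?

We show that for correlators of a bounded number of fermions it does not. For a typical instance of the $q$-body model on $n$ fermions, we approximate such correlators to any fixed inverse polynomial error by a deterministic classical algorithm. At inverse temperature $\beta$ and time $t$ it takes $n^{O((1+\beta+t)^4)}$ steps. This is quasi-polynomial at the scrambling time $t=\Theta(\log n)$, and at all polylogarithmic $\beta$ and $t$. Two cases of interest are:
\begin{enumerate}
\item \textbf{Thermal correlators}, including out-of-time-order correlators.
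\item \textbf{Quenches} from any initial state that is independent of the couplings and whose few-body expectations are known.
\end{enumerate}
The expensive part of the algorithm does not read the instance, and it outputs only $O(\log n)$ bits. Given these bits, the algorithm runs in polynomial time for all $\beta,t\le n^{(q-2)/4-\delta}$, where $\delta>0$ is arbitrary.

We interpolate from the disorder average to the given instance and bound the second moment of the resulting random polynomial, which resembles that of Eldar and Mehraban for random permanents. The new ingredients are an inequality for Majorana operators separated by arbitrary unitaries, and an algorithm for disorder averages that needs no information about phase transitions.
\end{abstract}

\section{Introduction}

\subsection{Complexity of simulating the SYK model}

Let $\gamma_1,\dots,\gamma_n$ be Majorana operators, let $q\ge4$ be even, and put $N=\binom nq$. The SYK Hamiltonian \cite{SY93,Kit15,MS16} is
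\begin{equation}\label{eq:H}
H=\sigma\sum_{I=\{i_1<\dots<i_q\}}g_I\,\Gamma_I,\qquad \Gamma_I=i^{q/2}\gamma_{i_1}\cdots\gamma_{i_q},\qquad \sigma^2=n/N,
\end{equation}
where the couplings $g_I$ are independent standard Gaussians. Much of the interest in it concerns real-time quantities such as the out-of-time-order correlator (OTOC)
\begin{equation}\label{eq:otoc}
\frac{\Tr\big(e^{-\beta H}\gamma_1(t)\gamma_2\gamma_1(t)\gamma_2\big)}{\Tr e^{-\beta H}},\qquad \gamma_1(t)=e^{iHt}\gamma_1e^{-iHt}.
\end{equation}
At fixed temperature, this quantity is expected to move away from its initial value at the \emph{scrambling time} $t=\Theta(\log n)$, when $\gamma_1(t)$ has spread over the whole system \cite{MS16,RSS18}.

The model has been a prominent candidate for quantum advantage. Its time evolution has efficient quantum circuits \cite{BBN19}, while its low-energy states are far from Gaussian \cite{HO22} and have large circuit complexity \cite{ACKK25}. The natural task is to compute a correlator for a \emph{given} $g$ to inverse polynomial error. This is the accuracy that a quantum computer achieves, and it suffices to tell instances apart \cite{Zlo26}.

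For static observables the task has turned out to be easy. Zlokapa and Kiani \cite{ZK26} argued by a non-rigorous path integral that it takes quasi-polynomial time at every fixed temperature. Zlokapa \cite{Zlo26} proved this at high temperature. Schmidhuber and Zlokapa \cite{SZ26} then gave a polynomial time algorithm at every fixed temperature.

Two possible sources of advantage are singled out in \cite{ZK26}. One is real-time evolution, since their method does not reach OTOCs beyond constant time. The other is the dependence on $\beta$, which is exponential for their algorithm and may be polynomial for a quantum one. Swingle \cite{Swi26} has developed diagrammatic rules for single-instance observables, including real-time ones at short times. See also \cite{LQVZ26} for recent work on classical algorithms for OTOCs in chaotic dynamics. We know of no algorithm for SYK correlators at the scrambling time that is proved to run in subexponential time. Table \ref{table:1} summarizes the situation.

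\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|}
\hline
 & earlier work & this work\\
\hline
static, $\beta=O(1)$ & polynomial \cite{SZ26} & polynomial\\
\hline
$\beta,t\le\poly\log n$ & ? & quasi-polynomial\\
\hline
$\beta,t\le n^{(q-2)/4-\delta}$ & ? & polynomial, with $O(\log n)$ bits of advice\\
\hline
\end{tabular}
\caption{Proven classical running times for few-body SYK correlators with error $n^{-A}$, for fixed $A$. A question mark means that we know of no subexponential bound covering the stated range.}
\label{table:1}
\end{table}

\subsection{Interpolating in the disorder}

Barvinok's method \cite{Bar16} approximates a partition function from its Taylor series at an easy point, provided that no complex roots are in the way. Eldar and Mehraban \cite{EM18} adapted it to random inputs. They considered $\mathrm{Per}(J+zA)$, where the all-ones matrix $J$ plays the role of the mean and $A$ is the fluctuation. The coefficients of this polynomial are orthogonal, which gives a bound on its second moment. Jensen's formula then bounds the number of its roots.

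Second moments have since been used in this way for spin glasses \cite{BHLLR25} and for SYK \cite{ZK26,Zlo26}, with the inverse temperature as the variable. For dynamics that choice is problematic. Real time is imaginary temperature, and the SYK partition function is predicted to have zeros on the imaginary axis at constant distance from the origin \cite{ZK26}.

Our variable, like that of \cite{EM18}, is the size of the fluctuation about the mean. Keep $\beta$ and $t$ fixed and expand the quantity of interest in Hermite polynomials of the couplings, $F=\sum_kF_k$. The series $\sum_kz^kF_k$ equals the disorder average at $z=0$ and the value on our instance at $z=1$. It is the analogue of $\mathrm{Per}(J+zA)$ for a function that is not multilinear. Hermite expansions play a related role for noisy boson sampling in \cite{KK14}.

\subsection{Main results}

\begin{theorem*}[Informal version of Theorem \ref{thm:main}]
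Fix an even $q\ge4$ and constants $A,\delta>0$. Consider a thermal or quench correlator of a bounded number of Majorana operators, whose inverse temperature and evolution times add up to at most $T$, where $1\le T\le n^{(q-2)/4-\delta}$. A deterministic algorithm approximates it to within $n^{-A}$ on a $1-o(1)$ fraction of instances. The algorithm has two stages. The first does not read the couplings, takes time $n^{O(T^4)}$, and outputs $O(\log n)$ bits. The second takes time $\poly(n)$.
\end{theorem*}

For $T=O(1)$ this is polynomial time, which recovers the first row of Table \ref{table:1} by a different method and extends it to real time. For $T=\poly\log n$ it is quasi-polynomial time. Throughout the stated range, which is $T\le n^{1/2-\delta}$ for $q=4$, each correlator is approximated by classical circuits of polynomial size.

\subsection{The second moment of the interpolating polynomial}

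Let $Z$ be the partition function and let $F/Z$ be the correlator. We prove that for every fixed $k$
\[
\sum_{j\ge k}\E|F_j|^2\le\frac{2\lambda^k}{k!}\,(\E Z)^2,\qquad \lambda=T^2n^{1-q/2}\,\poly\log n .
\]
Hence a constant number of terms gives error $n^{-A}$. By the argument of \cite{EM18}, the roots of the polynomial associated with $Z$ typically lie at distance at least about $\lambda^{-1/2}$ from the origin. There are therefore no roots to steer around. We evaluate the polynomials directly, and use the absence of roots to keep the denominator away from zero.

The displayed bound follows from an estimate on the $k$-th derivatives of $F$ that holds for \emph{every} $g$. For $k=1$ this is essentially the known bound $\sum_I\langle\phi|\Gamma_I|\phi\rangle^2=O(n^{q/2})$ on the commutation index \cite{HO22,ACKK25,Lin24}, which \cite{ACKK25} used to prove concentration. For $k>1$ the operators $\Gamma_I$ are separated by time evolutions over which we have no control. We keep track of rank, since no unitary can change it. The map $X\mapsto\sum_i\gamma_iX\gamma_i$ has norm $n$, but we show that it stretches a matrix of rank $r$ by only $O(\sqrt{n\log 2r})$. This is a fermionic counterpart of the Faber--Krahn inequality for small subsets of the hypercube \cite{FT05}.

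\subsection{Computing the coefficients}

For the permanent, the value at $z=0$ is simply $n!$. For SYK the disorder average is itself a difficult object, and even the limit of its free energy was determined only recently \cite{He26}. We need averages at finite $n$, in real time and to high precision.

We cut the evolution into $L=O(T^2)$ short pieces and represent each by its symbol in a Grassmann algebra. Because the pieces are short, the logarithm of the averaged product has a convergent Taylor series. Its coefficients are polynomials in fewer than $L^2$ collective variables, so the remaining integral can be done exactly in time $n^{O(L^2)}$. That integral has enormous cancellations. Nevertheless, H\"older's inequality shows that a small error in the logarithm causes only a small error relative to $\E Z$.

Several parts of this scheme have precedents. Integrating out short-time modes is the usual first step in the renormalization of fermions \cite{GK85}. The collective variables discretize the bilocal field of \cite{Kit15,MS16}. A cluster expansion over Wick pairs was introduced for SYK in \cite{Zlo26}, where it requires high temperature. Here it requires only that each piece be short.

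\subsection{Discussion and future work}

\subsubsection{Implications for quantum advantage}
Within our range of $T$, few-body correlators of random SYK instances give no superpolynomial advantage over classical circuits. Any such advantage over uniform algorithms must come from computing a short table of disorder averages, which is the same for all instances. We make no claim about sampling, about observables on many fermions, or about ground states.

\subsubsection{Improving the parameters}
At the scrambling time our uniform algorithm takes time $n^{O(\log^4n)}$, and we do not know how to make this polynomial. The exponent $T^4$ is unlikely to be optimal: for static observables the non-rigorous analysis of \cite{ZK26} gives an exponent of order $\beta\log n$. Our exponents also grow with the accuracy parameter $A$. Finally, the second moment bound gives nothing once $T$ exceeds $n^{(q-2)/4}$.

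\section{Preliminaries}

\subsection{Notation}

Throughout, $n$ is even and sufficiently large, and $D=2^{n/2}$. The $\gamma_i$ are Hermitian $D\times D$ matrices with $\gamma_i\gamma_j+\gamma_j\gamma_i=2\delta_{ij}$. Any two such families are unitarily conjugate. We write $\tr=\Tr/D$. For $S\subseteq[n]$, the \emph{monomial} $\gamma_S$ is the product of the $\gamma_i$, $i\in S$, in increasing order. The monomials are unitary and form an orthonormal basis for the inner product $\tr(X^\dagger Y)$. We write $\|X\|$ for the operator norm and $\|X\|_2=(\Tr X^\dagger X)^{1/2}$.

\begin{definition}\textbf{Words and correlators}

\noindent
A \emph{word} is a matrix-valued function of the couplings of the form
\[
W(g)=e^{-a_1H}\gamma_{S_1}\,e^{-a_2H}\gamma_{S_2}\cdots e^{-a_dH}\gamma_{S_d},\qquad \re a_j\ge0 .
\]
Its \emph{size} is $d+\sum_j|S_j|$, its \emph{length} is $\sum_j|a_j|$, and its \emph{inverse temperature} is $\beta=\sum_j\re a_j$. Put
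\[
Z(g)=\tr e^{-\beta H},\qquad \Zb=\E Z,\qquad F(g)=\Tr(\rho\,W(g)).
\]
In the \emph{thermal case} $\rho=\mathrm{Id}/D$. In the \emph{quench case} $\beta=0$, and $\rho$ is any density matrix that does not depend on $g$. The \emph{correlator} is $F/Z$.
\end{definition}

For example, \eqref{eq:otoc} is the thermal case with $(a_1,\dots,a_4)=(\beta-it,it,-it,it)$.

We fix constants $b$, $A\ge1$ and $0<\delta<1/2$. Implied constants may depend on these and on $q$. We consider words of size at most $b$ and length at most an integer $T$, where
\begin{equation}\label{eq:T}
1\le T\le n^{(q-2)/4-\delta}.
\end{equation}
As inputs, the $a_j$ are elements of $\mathbb Q[i]$ with $\poly(n)$ bits. Set
\begin{equation}\label{eq:lambda}
K=\lceil(2A+2)/\delta\rceil,\qquad \lambda=T^2n^{1-q/2}\,(4q^3K\ln n)^{q/2}.
\end{equation}
Since $\sigma^2\le q^qn^{1-q}$, for large $n$ we have $\sigma T\le1$ and $\lambda\le n^{-\delta}\le1/2$.

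\subsection{Standard facts}

Since $\tr H=0$, convexity gives $Z\ge1$. If $\re b_j\ge0$ and $\sum_j\re b_j=\beta$, then H\"older's inequality for Schatten norms gives
\begin{equation}\label{eq:holder}
\Big|\tr\prod_j e^{-b_jH}Y_j\Big|\le Z\prod_j\|Y_j\| .
\end{equation}
In particular $|F|\le Z$.

We parametrize positions in a word by $s\in[0,d]$, with $[j-1,j]$ running through the factor $e^{-a_jH}$, and we put $a(s)=a_j$ on that interval. Let $W[\mathbf s,\mathbf I]$ be the word with $\Gamma_{I_u}$ inserted at position $s_u$, for $u=1,\dots,k$. Writing $\partial_I=\partial/\partial g_I$, Duhamel's formula reads
\begin{equation}\label{eq:duhamel}
\partial_{I_1}\cdots\partial_{I_k}W=(-\sigma)^k\int_{[0,d]^k}a(s_1)\cdots a(s_k)\,W[\mathbf s,\mathbf I]\,d\mathbf s,\qquad \int_0^d|a(s)|\,ds\le T .
\end{equation}

For a multi-index $\alpha=(\alpha_I)$ let $\He_\alpha(g)=\prod_I\He_{\alpha_I}(g_I)$, where $\He_m$ is the monic Hermite polynomial. These are orthogonal, with $\E\,\He_\alpha^2=\alpha!$. The function $F$ and its derivatives grow at most exponentially, so in $L^2$
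\[
F=\sum_{k\ge0}F_k,\qquad F_k=\sum_{|\alpha|=k}\E[\partial^\alpha F]\,\frac{\He_\alpha}{\alpha!},\qquad \E[\partial^\alpha F]=\E[F\,\He_\alpha].
\]
Moreover,
\begin{equation}\label{eq:poincare}
\E\sum_{I_1,\dots,I_k}|\partial_{I_1}\cdots\partial_{I_k}F|^2=\sum_{j\ge k}\frac{j!}{(j-k)!}\,\E|F_j|^2\ \ge\ k!\sum_{j\ge k}\E|F_j|^2 .
\end{equation}
We use the same notation for $Z$, which is the thermal case of the word $e^{-\beta H}$.

\section{The correlator as a random polynomial}

The main estimate of this section is the following.

\begin{lemma}\label{lem:tail}\textbf{Second moment bound}

\noindent
We have $\E Z^2\le2\Zb^2$. For $1\le k\le K$, in both the thermal and the quench case,
\[
\sum_{j\ge k}\E|F_j|^2\le\frac{2\lambda^k}{k!}\,\Zb^2 .
\]
\end{lemma}

Before proving it we record its consequence for roots, following \cite{EM18}. Define the interpolating polynomial
\[
P_g(z)=\frac1{\Zb}\sum_{k<K}z^kZ_k(g),\qquad P_g(0)=1 .
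\]

\begin{proposition}\label{prop:roots}
The expected number of roots of $P_g$ in the disk $|z|\le r$ is at most $6\lambda r^2$. Consequently $|P_g(1)|\ge1/2$ with probability at least $1-24K^2\lambda$.
\end{proposition}

\begin{proof}
By orthogonality and Lemma \ref{lem:tail},
\[
\E|P_g(z)|^2\le1+2\big(e^{\lambda|z|^2}-1\big)\le e^{2\lambda|z|^2}.
\]
Let $N_r$ be the number of roots in $|z|\le r$. Jensen's formula on the circle of radius $2r$, followed by concavity of the logarithm, gives
\[
\ln2\cdot\E N_r\le\int_0^{2\pi}\E\ln|P_g(2re^{i\vartheta})|\,\frac{d\vartheta}{2\pi}\le4\lambda r^2 .
\]
Now take $r=2K$. With probability at least $1-24K^2\lambda$ every root $z_j$ has $|z_j|>2K$. In that case $|P_g(1)|=\prod_j|1-1/z_j|\ge(1-\frac1{2K})^K\ge\frac12$.
\end{proof}

\subsection{Majorana operators separated by unitaries}

Let $\Phi(X)=\sum_{i=1}^n\gamma_iX\gamma_i$. Its eigenvectors are the monomials:
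\[
\Phi(\gamma_S)=(-1)^{|S|}\,\omega(S)\,\gamma_S,\qquad \omega(S)=n-2|S| .
\]
So $\|\Phi(X)\|_2$ is determined by the distribution of the operator size $|S|$ in $X$, in the sense of \cite{RSS18}.

\begin{lemma}\label{lem:rank}\textbf{Matrices of low rank}

\noindent
If $X$ has rank at most $r$, then $\|\Phi(X)\|_2\le2\sqrt{n\ln(2r)}\,\|X\|_2$.
\end{lemma}

\begin{proof}
Assume $\|X\|_2=1$. Then $p_X(S)=|\Tr(\gamma_S^\dagger X)|^2/D$ is a probability distribution on subsets of $[n]$. Writing $\E_X$ for expectation under $p_X$, we have $\|\Phi(X)\|_2^2=\E_X\,\omega^2$.

Suppose first that $X=|\phi\rangle\langle\chi|$ for unit vectors $\phi,\chi$. If $|B|$ is even then $\gamma_B\gamma_S\gamma_B^\dagger=(-1)^{|B\cap S|}\gamma_S$. Hence
\[
\E_X(-1)^{|B\cap S|}=\Tr(X^\dagger\gamma_BX\gamma_B^\dagger)=\langle\phi|\gamma_B|\phi\rangle\,\overline{\langle\chi|\gamma_B|\chi\rangle}.
\]
Expand $e^{u\omega(S)}=\prod_i(\cosh u+(-1)^{|\{i\}\cap S|}\sinh u)$ and keep the part that is even in $u$. For complex $u$ with $\cosh u\ne0$ this gives
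\begin{equation}\label{eq:cosh}
\E_X\cosh(u\omega)=(\cosh u)^n\sum_{|B|\text{ even}}(\tanh u)^{|B|}\,\langle\phi|\gamma_B|\phi\rangle\,\overline{\langle\chi|\gamma_B|\chi\rangle}.
\end{equation}

We use this identity twice. The entrywise conjugates $\bar\gamma_i$ satisfy the Majorana relations, so there is a unitary $U$ with $U\bar\gamma_iU^\dagger=\gamma_i$ for all $i$. For $\chi=U\bar\phi$ we have $\overline{\langle\chi|\gamma_B|\chi\rangle}=\langle\phi|\gamma_B|\phi\rangle$. Since $i^{|B|/2}\gamma_B$ is Hermitian,
\[
\langle\phi|\gamma_B|\phi\rangle^2=(-1)^{|B|/2}\,|\langle\phi|\gamma_B|\phi\rangle|^2 .
\]
Take this $\chi$ and $u=i\vartheta$ with $0\le\vartheta<\pi/2$. The signs in \eqref{eq:cosh} cancel, and its left side is $\E_X\cos(\vartheta\omega)\le1$. With $x=\tan^2\vartheta$ we obtain, for every unit vector $\phi$ and every $x\ge0$,
\begin{equation}\label{eq:gen}
\sum_{|B|\text{ even}}x^{|B|/2}\,|\langle\phi|\gamma_B|\phi\rangle|^2\le(1+x)^{n/2}.
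\end{equation}
Now let $\chi$ be arbitrary and $u$ real. By \eqref{eq:cosh}, \eqref{eq:gen} and Cauchy--Schwarz,
\[
\E_X\cosh(u\omega)\le(\cosh u)^n(1+\tanh^2u)^{n/2}=(\cosh2u)^{n/2}\le e^{nu^2}.
\]

For general $X$, take a singular value decomposition $X=\sum_{j\le r}s_jX_j$, with $X_j$ of rank one, $\|X_j\|_2=1$ and $\sum s_j^2=1$. Cauchy--Schwarz gives $p_X\le\sum_jp_{X_j}$, so $\E_X\cosh(u\omega)\le re^{nu^2}$. The function $y\mapsto\cosh(u\sqrt y)$ is convex. Therefore
\[
\tfrac12e^{u\|\Phi(X)\|_2}\le\cosh\big(u\|\Phi(X)\|_2\big)\le re^{nu^2}.
\]
Choosing $u=\sqrt{\ln(2r)/n}$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:insert}\textbf{Many insertions}

\noindent
For all unit vectors $\phi$ and all unitaries $U_0,\dots,U_k$,
\[
\sum_{I_1,\dots,I_k}\big|\langle\phi|U_k\Gamma_{I_k}U_{k-1}\cdots U_1\Gamma_{I_1}U_0|\phi\rangle\big|^2\le(4nqk\ln n)^{qk/2}.
\]
\end{lemma}

\begin{proof}
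Let $p=qk$. Write each $\Gamma_I$ as a phase times a product of $q$ Majorana operators, and enlarge the sum to all index sequences in $[n]^p$. It suffices to bound
\[
\sum_{i_1,\dots,i_p}\big|\langle\phi|U_p'\gamma_{i_p}U'_{p-1}\cdots\gamma_{i_1}U_0'|\phi\rangle\big|^2
\]
for arbitrary unitaries $U_j'$. This sum equals $\langle\phi|X_p|\phi\rangle$, where $X_0=U_0'|\phi\rangle\langle\phi|U_0'^\dagger$ and $X_j=U_j'\Phi(X_{j-1})U_j'^\dagger$. The rank of $X_{j-1}$ is at most $n^{j-1}$. By Lemma \ref{lem:rank}, $\|X_j\|_2\le2\sqrt{np\ln n}\,\|X_{j-1}\|_2$ for $j\le p$. Hence $\langle\phi|X_p|\phi\rangle\le\|X_p\|_2\le(4np\ln n)^{p/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
Fix $g$ and positions $\mathbf s$. Consider the vector $v\in\C^{N^k}$ with entries $v_{\mathbf I}=\Tr(\rho W[\mathbf s,\mathbf I])$. We claim that its Euclidean norm satisfies
\begin{equation}\label{eq:v}
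|v|\le Z\,(4nqk\ln n)^{qk/4}.
\end{equation}
In the quench case all the factors between insertions are unitary. The claim then follows from Lemma \ref{lem:insert} by writing $\rho$ as a mixture of pure states.

In the thermal case, the insertions split the exponentials of $W$ into factors $e^{-b_jH}$. Regard $v=v(\mathbf b)$ as an entire function of these exponents. The real part of $\mathbf b$ lies in the simplex $\{x\ge0:\sum_jx_j=\beta\}$. For $x$ in this simplex let $M(x)=\sup_{y\text{ real}}|v(x+iy)|$, which is finite. Given $x',x''$ in the simplex, apply the three lines theorem to
\[
\zeta\mapsto v\big(x'+\zeta(x''-x')+iy\big),\qquad 0\le\re\zeta\le1 .
\]
It shows that $M\le\max(M(x'),M(x''))$ on the segment from $x'$ to $x''$. So $M$ is largest at a vertex of the simplex. At a vertex, one exponential is $e^{-\beta H}$ times a unitary, and all the others are unitary. Move $e^{-\beta H}$ to the front by cyclicity and evaluate the trace in an eigenbasis of $H$. The triangle inequality and Lemma \ref{lem:insert} now give \eqref{eq:v}.

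By \eqref{eq:duhamel}, \eqref{eq:v} and Minkowski's inequality, for $k\le K$,
\[
\sum_{I_1,\dots,I_k}|\partial_{I_1}\cdots\partial_{I_k}F|^2\le(\sigma T)^{2k}(4nqk\ln n)^{qk/2}Z^2\le\lambda^kZ^2 .
\]
Then \eqref{eq:poincare} gives $\sum_{j\ge k}\E|F_j|^2\le\lambda^k\,\E Z^2/k!$. The case $F=Z$, $k=1$ reads $\E Z^2-\Zb^2\le\lambda\,\E Z^2$. Since $\lambda\le1/2$, we get $\E Z^2\le2\Zb^2$, and the lemma follows.
\end{proof}

\subsection{Symmetries of the coefficients}

For a multi-index $\alpha$, let $S(\alpha)$ be the set of $i\in[n]$ for which $|\{j:i\in S_j\}|+\sum_{I\ni i}\alpha_I$ is odd.

\begin{lemma}\label{lem:sym}\textbf{Few distinct coefficients}

\noindent
There are scalars $c_\alpha$ such that $\E[\partial^\alpha W]=c_\alpha\gamma_{S(\alpha)}$ and $|c_\alpha|\le\Zb$. Every $c_\alpha$ with $|\alpha|<K$ equals one of $O(1)$ representatives, up to sign. The representative and the sign can be found in polynomial time.
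\end{lemma}

\begin{proof}
Consider the automorphism of the matrix algebra that negates $\gamma_i$ and fixes the other $\gamma_j$. Its effect on $H$ is to negate the couplings $g_I$ with $I\ni i$, and this preserves the law of $g$. So it multiplies $\E[\partial^\alpha W]=\E[W\He_\alpha]$ by $-1$ if $i\in S(\alpha)$, and by $1$ otherwise. The only matrices with this behavior for all $i$ are the multiples of $\gamma_{S(\alpha)}$. Thus
\begin{equation}\label{eq:c}
c_\alpha=\E\tr\big(\partial^\alpha W\cdot\gamma_{S(\alpha)}^\dagger\big).
\end{equation}
By \eqref{eq:holder} and \eqref{eq:duhamel}, $|c_\alpha|\le(\sigma T)^{|\alpha|}\Zb\le\Zb$.

Next, a permutation $\tau$ of $[n]$ that fixes $\bigcup_jS_j$ pointwise induces an automorphism $\gamma_i\mapsto\gamma_{\tau(i)}$. It acts on the couplings by a signed permutation. Hence $c_{\tau\alpha}=\pm c_\alpha$, with the sign obtained by sorting the permuted monomials. If $|\alpha|<K$, some such $\tau$ moves all the indices used by $\alpha$ into a fixed set of size at most $b+qK$. There are $O(1)$ multi-indices of degree less than $K$ on that set.
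\end{proof}

\section{Computing disorder averages}

In this section $W$ is any word of size $O(1)$ and length at most $T$. We compute $\E\tr W$ with additive error $\eta\Zb$, where $\eta=n^{-O(1)}$ and $\eta\le1$.

Cut each exponential of $W$ into equal pieces. This writes $W$ as a product of $L=O(T^2)$ factors, which we call \emph{slots}. Each slot $l$ holds either a monomial, in which case we put $a_l=0$, or an exponential $e^{-a_lH}$ with
\begin{equation}\label{eq:short}
|a_l|\le\frac1{24\,q^2\,4^q\,T}.
\end{equation}
From now on the $a_l$ denote these new exponents. They still satisfy $\sum_l|a_l|\le T$ and $\sum_l\re a_l=\beta$.

Let $\mathcal A$ be the Grassmann algebra with anticommuting generators $\theta_i^l$, for $i\in[n]$ and $l\in[L]$. Let $\|\cdot\|_1$ be the sum of the absolute values of the coefficients in the monomial basis. This norm is submultiplicative, and even elements of $\mathcal A$ commute with everything. Write $\theta_S^l$ for the product of the $\theta_i^l$, $i\in S$, in increasing order. Define linear maps by
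\[
\sym_l(\gamma_S)=\theta_S^l,\qquad \Lambda(\theta^1_{B_1}\cdots\theta^L_{B_L})=\tr(\gamma_{B_1}\cdots\gamma_{B_L}).
\]
Then $\tr(Y_1\cdots Y_L)=\Lambda(\sym_1(Y_1)\cdots\sym_L(Y_L))$ for all matrices $Y_l$. Put
\[
R(z)=\E\prod_{l=1}^L\sym_l\big(e^{-\sqrt z\,a_lH}\big),\qquad G^{ll'}=\sum_{i=1}^n\theta_i^l\theta_i^{l'} .
\]
Since $g$ is symmetric, $R$ is an entire function of $z$. Its values are even. If $Q_W$ is the ordered product of the symbols of the monomial slots, then $\|Q_W\|_1=1$ and
\begin{equation}\label{eq:rep}
\E\tr W=\Lambda\big(Q_WR(1)\big).
\end{equation}

The algorithm rests on four lemmas. The first is the reason that cancellations do no harm.

\begin{lemma}\label{lem:stable}\textbf{Stability}

\noindent
For every $Q\in\mathcal A$ we have $|\Lambda(QR(1))|\le\|Q\|_1\Zb$.
\end{lemma}

\begin{proof}
We may assume $Q=\theta^1_{B_1}\cdots\theta^L_{B_L}$. Checking on monomials shows that
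\[
\theta_i^l\sym_l(Y)=\sym_l\big(\tfrac12(\gamma_iY\pm Y\gamma_i)\big),
\]
with the plus sign for even $Y$ and the minus sign for odd $Y$. Iterating, $\theta^l_{B_l}\sym_l(e^{-a_lH})=\sym_l(Y_l)$, where $Y_l$ is an average of matrices $Ue^{-a_lH}U'$ with $U,U'$ unitary. So $\Lambda(QR(1))=\E\tr(Y_1\cdots Y_L)$, and \eqref{eq:holder} applies.
\end{proof}

\begin{lemma}\label{lem:log}\textbf{Convergence of the logarithm}

\noindent
There are even elements $V_m\in\mathcal A$ with $\|V_m\|_1\le nL\,2^{-m}$ such that $R(z)=\exp\sum_{m\ge1}z^mV_m$ for $|z|<2$.
\end{lemma}

\begin{proof}
A \emph{chord} $c=(I,l,t,l',t')$ consists of a $q$-set $I$ and two \emph{endpoints} $(l,t),(l',t')\in[L]\times[0,1]$. Its \emph{support} is $I\times\{l,l'\}$, a set of at most $2q$ points of $[n]\times[L]$. Give chords the complex measure $d\mu=\frac12\sigma^2a_la_{l'}\,dt\,dt'$, with counting measure on $I,l,l'$.

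Given chords $c_1,\dots,c_m$, form in each slot $l$ the product of the operators $\Gamma_I$ over all endpoints in that slot, in order of increasing $t$. Apply $\sym_l$ and multiply over the slots. The result $w(c_1,\dots,c_m)$ is an even monomial times a phase. Expanding the exponentials and pairing the Gaussians gives
\begin{equation}\label{eq:chords}
R(z)=\sum_{m\ge0}\frac{z^m}{m!}\int w(c_1,\dots,c_m)\,d\mu^{m}.
\end{equation}
Here we used that the number of pairings of $2m$ objects, divided by $(2m)!$, is $1/(2^mm!)$.

Call two chords adjacent if their supports meet. Even monomials on disjoint index sets commute, and the symbol of their product is the product of their symbols. So $w$ is multiplicative over connected components.

For $B\subseteq[n]\times[L]$, let $R_B$ be the series \eqref{eq:chords} restricted to chords supported in $B$. Let $\zeta(S)$ be the series restricted to nonempty connected tuples whose supports have union $S$. For $x\in B$, separating the component that covers $x$ gives
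\begin{equation}\label{eq:rec}
R_B=R_{B\setminus x}+\sum_{S:\ x\in S\subseteq B}\zeta(S)\,R_{B\setminus S}.
\end{equation}

The chords whose support contains a given point $(i,l)$ have $|\mu|$-mass at most
\[
\sigma^2\tbinom{n-1}{q-1}|a_l|\,T=q|a_l|T\le\nu:=\frac1{24\,q\,4^q}.
\]
So the chords adjacent to a given chord have mass at most $2q\nu$. In a connected $m$-tuple covering $x$, choose a chord that covers $x$ and a spanning tree. By Cayley's formula, such tuples have mass at most $m^{m-1}\nu(2q\nu)^{m-1}$. Using $m^{m-1}/m!\le e^m$ and $|S|\le2qm$, we get for $|z|\le2$
\begin{equation}\label{eq:kp}
\sum_{S\ni x}2^{|S|}\|\zeta(S)\|_1\le\frac1{2q}\sum_{m\ge1}\big(4eq\,4^q\nu\big)^m\le\frac12 .
\end{equation}

We now run Dobrushin's induction \cite{Dob96} in the even subalgebra of $\mathcal A$. We claim that for $|z|\le2$ each $R_B$ is invertible, and that for $x\in B$
\[
R_B=R_{B\setminus x}(1+E_{B,x}),\qquad \|E_{B,x}\|_1\le\tfrac12 .
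\]
The induction is on $|B|$, starting from $R_\emptyset=1$. By the hypothesis for smaller sets, $R_{B\setminus S}R_{B\setminus x}^{-1}$ is a product of $|S|-1$ factors of the form $(1+E)^{-1}$, each of norm at most $2$. The claim for $B$ then follows from \eqref{eq:rec} and \eqref{eq:kp}.

Removing the $nL$ points one at a time writes $R=e^V$, where $V$ is a sum of $nL$ terms $\ln(1+E_{B,x})$. Thus $V$ is analytic, $V(0)=0$, and $\|V(z)\|_1\le nL\ln2$ for $|z|\le2$. Cauchy's estimate bounds its coefficients.
\end{proof}

The next lemma is proved in Appendix \ref{app:diagrams}.

\begin{lemma}\label{lem:deriv}\textbf{Computing the Taylor coefficients}

\noindent
Let $p=O(\log n)$. In time $n^{O(\log 2T)}$ one can compute a polynomial $\tilde V$ in the $G^{ll'}$, $l<l'$, such that $\|\tilde V-\sum_{m\le p}V_m\|_1\le\eta/8$. Its coefficients lie in $\mathbb Q[i]$ and have a common denominator, and all these numbers have $\poly(n)$ bits.
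\end{lemma}

\begin{lemma}\label{lem:integral}\textbf{The remaining integral}

\noindent
Let $\tilde V$ be such a polynomial, with constant term $v_0$. Then $e^{-v_0}\Lambda(Q_We^{\tilde V})$ can be computed exactly in time $n^{O(L^2)}$.
\end{lemma}

\begin{proof}
The $G^{ll'}$ commute and satisfy $(G^{ll'})^{n+1}=0$. We may therefore work with polynomials of degree at most $n$ in each of these $\binom L2$ variables. Such a polynomial has at most $(n+1)^{L^2}$ coefficients. Among them $e^{\tilde V-v_0}=\sum_{j\le nL^2}(\tilde V-v_0)^j/j!$, which we compute directly.

It remains to find $\Lambda(Q_W\prod_{l<l'}(G^{ll'})^{k_{ll'}})$ for all exponents $k_{ll'}\le n$. Up to the factorials $k_{ll'}!$, these are the coefficients of the polynomial
\begin{equation}\label{eq:genfun}
\Lambda\Big(Q_W\exp\sum_{l<l'}x_{ll'}G^{ll'}\Big)=\pm\prod_{i=1}^n\Lambda\Big(Q_i\exp\sum_{l<l'}x_{ll'}\theta_i^l\theta_i^{l'}\Big).
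\end{equation}
Here $Q_W=\pm Q_1\cdots Q_n$, where $Q_i$ is a monomial in $\theta_i^1,\dots,\theta_i^L$.

To justify the factorization, take for each $i$ a monomial $M_i$ of degree $m_i$ in $\theta_i^1,\dots,\theta_i^L$, written in increasing order of slots. Sorting $M_1\cdots M_n$ by slot only exchanges generators with different lower indices, and the corresponding $\gamma_i$ anticommute too. So
\[
\Lambda(M_1\cdots M_n)=\tr(\gamma_1^{m_1}\cdots\gamma_n^{m_n})=\prod_i\mathbf 1[m_i\text{ even}]=\prod_i\Lambda(M_i).
\]

Each factor on the right of \eqref{eq:genfun} is multilinear in $x$ and can be expanded in time $2^{O(L^2)}$. Multiplying the factors takes time $n^{O(L^2)}$. Since $L\le\poly(n)$, all the numbers involved have $\poly(n)$ bits.
\end{proof}

\begin{mdframed}
\begin{algorithm}[Averaging a word]\label{alg:avg}\normalfont\hfill
\begin{enumerate}
\item \textbf{Input:} a word $W$ of size $O(1)$ and length at most $T$, and a precision $\eta$.
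\item \textbf{Parameters:} cut $W$ into $L=O(T^2)$ slots satisfying \eqref{eq:short}. Set $p=\lceil\log_2(8nL/\eta)\rceil$.
\item \textbf{Main:} compute $\tilde V$ by Lemma \ref{lem:deriv}. Compute $e^{-v_0}\Lambda(Q_We^{\tilde V})$ by Lemma \ref{lem:integral}.
\item \textbf{Output:} $\Lambda(Q_We^{\tilde V})$, rounded to within $\eta/2$.
\end{enumerate}
\end{algorithm}
\end{mdframed}

\begin{claim}\label{cl:alg}\textbf{Correctness of Algorithm \ref{alg:avg}}

\noindent
The algorithm runs in time $n^{O(T^4)}$, and its output is within $\eta\Zb$ of $\E\tr W$.
\end{claim}

\begin{proof}
Let $\Delta=\tilde V-\sum_{m\ge1}V_m$. By Lemmas \ref{lem:log} and \ref{lem:deriv}, $\|\Delta\|_1\le\eta/8+nL2^{-p}\le\eta/4$. Since $e^{\tilde V}=e^\Delta R(1)$, equation \eqref{eq:rep} and Lemma \ref{lem:stable} give
\[
\big|\Lambda(Q_We^{\tilde V})-\E\tr W\big|=\big|\Lambda\big(Q_W(e^\Delta-1)R(1)\big)\big|\le(e^{\eta/4}-1)\Zb\le\eta\Zb/2 .
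\]
Rounding adds at most $\eta/2\le\eta\Zb/2$. We have $|v_0|\le\|\tilde V\|_1\le nL+1$, so $\poly(n)$ bits of $e^{v_0}$ suffice. The running time follows from Lemmas \ref{lem:deriv} and \ref{lem:integral} with $L=O(T^2)$.
\end{proof}

\section{Approximation of SYK correlators}

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
Fix an even $q\ge4$ and constants $b$, $A\ge1$ and $0<\delta<1/2$. Let $W$ be a word of size at most $b$ and length at most $T$, where $1\le T\le n^{(q-2)/4-\delta}$. There is a deterministic algorithm with the following two stages.
\begin{enumerate}
\item The first stage reads only $n$ and the description of $W$. It runs in time $n^{O(T^4)}$ and outputs a table of $O(\log n)$ bits.
\item The second stage reads the table and the couplings $g$. In the quench case it also reads the numbers $\Tr(\rho\gamma_S)$ with $|S|\le b+qK$, where $K=\lceil(2A+2)/\delta\rceil$. It runs in time $\poly(n)$.
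\end{enumerate}
With probability $1-O(n^{-\delta})$ over $g$, the second stage outputs the correlator $F/Z$ with additive error at most $n^{-A}$, and $Z$ with relative error at most $n^{-A}$.
\end{theorem}

\begin{proof}
Put $\eps=n^{-A}$ and $\eta=\eps\,n^{-1}N^{-K/2}$.

\paragraph{The first stage.}
The table contains $\ln\Zb$ to within $\eps/10$. For each of the representatives in Lemma \ref{lem:sym}, both for $W$ and for the word $e^{-\beta H}$, it also contains a number $\hat c_\alpha$ with
\[
|\hat c_\alpha-c_\alpha/\Zb|\le\eta .
\]
We have $|c_\alpha|\le\Zb$. Also $0\le\ln\Zb\le\poly(n)$, because $Z\le\exp(\beta\sigma\sum_I|g_I|)$. So the table has $O(1)$ entries of $O(\log n)$ bits each.

Claim \ref{cl:alg}, applied to $e^{-\beta H}$, gives $\Zb$ with relative error $\eta/10$. It therefore suffices to find each $c_\alpha$ to within $\eta\Zb/2$. For $\alpha=0$ this is Claim \ref{cl:alg} again. Otherwise let $k=|\alpha|$ and write $\partial^\alpha=\partial_{I_1}\cdots\partial_{I_k}$. By \eqref{eq:duhamel} and \eqref{eq:c},
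\[
c_\alpha=(-\sigma)^k\int_{[0,d]^k}a(s_1)\cdots a(s_k)f(\mathbf s)\,d\mathbf s,\qquad f(\mathbf s)=\E\tr\big(W[\mathbf s,\mathbf I]\,\gamma_{S(\alpha)}^\dagger\big).
\]
Up to a phase, $f(\mathbf s)$ is the averaged trace of a word of size $O(1)$ with the same length and inverse temperature as $W$. In particular $|f|\le\Zb$.

Divide $[0,d]^k$ into cubes of side $1/M$, for an integer $M$. Discard the cubes in which two coordinates range over the same interval. This changes the integral by at most $k^2(\sigma T)^k\Zb/M$. On each remaining cube the order of the insertions is fixed, and differentiating in $s_u$ replaces $\Gamma_{I_u}$ by $-a(s_u)[H,\Gamma_{I_u}]$. By \eqref{eq:holder} and Lemma \ref{lem:tail},
\[
|\partial f/\partial s_u|\le2T\,\E\big[\|H\|Z\big]\le2T\sigma\sum_I\E\big[|g_I|Z\big]\le2T\sigma N(\E Z^2)^{1/2}\le4N\Zb .
\]
Replace $f$ on each remaining cube by its value at the center. The total error is at most $(k^2+4kN)\Zb/M$, which is below $\eta\Zb/4$ for a suitable $M=\poly(n)$. Compute each of the $\poly(n)$ central values to within $\eta\Zb/4$ by Algorithm \ref{alg:avg}. Since $\sigma T\le1$, this gives $c_\alpha$ to within $\eta\Zb/2$.

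\paragraph{The second stage.}
Recover all the $\hat c_\alpha$ with $|\alpha|<K$ from the table, and evaluate
\[
\hat F=\sum_{|\alpha|<K}\hat c_\alpha\,\Tr(\rho\gamma_{S(\alpha)})\,\frac{\He_\alpha(g)}{\alpha!}.
\]
Define $\hat Z$ in the same way from the word $e^{-\beta H}$, with $\rho=\mathrm{Id}/D$. Output $\hat F/\hat Z$ for the correlator. For the partition function, output $\hat Z$ times the tabulated value of $\Zb$.

There are at most $N^K$ multi-indices in the sum, and $\lambda^K\le n^{-\delta K}\le\eps^2n^{-2}$. By orthogonality and Lemma \ref{lem:tail},
\[
\E\big|\hat F-F/\Zb\big|^2\le N^K\eta^2+2\lambda^K\le3\eps^2n^{-2}.
\]
The same bound holds for $\hat Z-Z/\Zb$ and for $P_g(1)-Z/\Zb$. By Markov's inequality, with probability $1-O(n^{-2})$ all three differences are at most $\eps/20$ in absolute value. By Proposition \ref{prop:roots}, $|P_g(1)|\ge1/2$ with probability $1-O(n^{-\delta})$.

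On these events $Z/\Zb\ge9/20$ and $|\hat Z|\ge2/5$. Using $|F|\le Z$,
\[
\Big|\frac{\hat F}{\hat Z}-\frac FZ\Big|\le\frac{|\hat F-F/\Zb|+|\hat Z-Z/\Zb|}{|\hat Z|}\le\frac\eps4 .
\]
Also $\hat Z$ approximates $Z/\Zb$ with relative error at most $\eps/9$. Together with the error in $\ln\Zb$, this gives $Z$ with relative error less than $\eps/2$.

\paragraph{Run-time.}
The first stage calls Algorithm \ref{alg:avg} polynomially many times. The second evaluates two polynomials of constant degree. Except with exponentially small probability, $|g_I|\le n$ for all $I$. In that case $O(\log n)$ bits of each $g_I$ and each $\Tr(\rho\gamma_S)$ suffice to keep the total error below $\eps$.
\end{proof}

\subsection{Natural special cases}

\begin{corollary}
Fix an even $q\ge4$ and constants $A,\delta>0$. Each of the following can be done deterministically, with additive error $n^{-A}$, on a $1-o(1)$ fraction of instances.
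\begin{enumerate}
\item \textbf{Scrambling.} For $\beta,|t|\le\poly\log n$, compute the OTOC \eqref{eq:otoc} in time $2^{\poly\log n}$.
\item \textbf{Quenches.} For $|t|\le\poly\log n$ and $|S|=O(1)$, compute $\langle\phi|e^{iHt}\gamma_Se^{-iHt}|\phi\rangle$ in time $2^{\poly\log n}$. Here $\phi$ is any fixed state whose few-body Majorana expectations are efficiently computable, such as a computational basis state or a Gaussian state.
\item \textbf{Long times and low temperatures.} For $\beta,|t|\le n^{(q-2)/4-\delta}$, compute the quantities above, or any local thermal expectation, in polynomial time, given $O(\log n)$ bits of advice that do not depend on the couplings.
\end{enumerate}
\end{corollary}

\begin{proof}
These are correlators of words of bounded size and length at most $\beta+4|t|$. Apply Theorem \ref{thm:main} with a smaller $\delta$. In the third item the advice is the table.
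\end{proof}

\begin{remark}
Without advice, the running time $\exp(O(T^4\log n))$ is still $2^{n^{1-\Omega(1)}}$ whenever $T\le n^{1/4-\Omega(1)}$.
\end{remark}

\appendix

\section{Proof of Lemma \ref{lem:deriv}}\label{app:diagrams}

As in \cite{PR17}, we gain by enumerating only connected objects. We also discard diagrams with many independent cycles, since each cycle costs a factor of $1/n$.

\paragraph{Diagrams.}
Fix the $2m$ endpoints $u=(l_u,t_u)$ of $m$ chords, with distinct times. Put $C(u,v)=\mathbf 1[l_u=l_v]\sgn(t_v-t_u)$, which is antisymmetric. For formal symbols $\psi_i(u)$ define
\[
\big\langle\psi_{i_1}(u_1)\cdots\psi_{i_k}(u_k)\big\rangle=\sum_{\mathcal M}\sgn(\mathcal M)\prod_{\{j<j'\}\in\mathcal M}\delta_{i_ji_{j'}}C(u_j,u_{j'})\prod_{j\text{ unmatched}}\theta_{i_j}^{l_{u_j}} .
\]
The sum is over partial matchings $\mathcal M$ of $[k]$. The sign is that of the permutation that moves the matched pairs to the front and keeps the unmatched symbols in order. The bracket changes sign when two symbols are exchanged, so we may treat the symbols as anticommuting.

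Wick's theorem for a product of Majorana operators follows by induction from $\sym_l(\gamma_iY)=(\theta_i^l+\partial/\partial\theta_i^l)\sym_l(Y)$. It says that $w(c_1,\dots,c_m)$ is the bracket of the product, over all chords, of $i^q\psi_I(u)\psi_I(v)$. Here $u,v$ are the endpoints of the chord and $\psi_I(u)=\prod_{i\in I}\psi_i(u)$ in increasing order. Since $q$ is even,
\[
\sum_Ii^q\psi_I(u)\psi_I(v)=\sum_I\prod_{i\in I}\psi_i(u)\psi_i(v)=\frac1{q!}\Big(\sum_{i=1}^n\psi_i(u)\psi_i(v)\Big)^q .
\]

Call each of the $q$ factors on the right a \emph{rail}. A rail has two \emph{ends}, one at $u$ and one at $v$. A \emph{diagram} $\mathcal D$ on $m$ labeled chords is a partial matching of the $2qm$ ends. It links the rails into paths and cycles, which we call \emph{strands}. All the rails of a strand must carry the same index $i$. Summing over that index gives a factor $n$ for a cycle, and a factor $G^{ll'}$ for a path whose unmatched ends lie in slots $l,l'$. Note that $G^{ll}=0$ and $G^{l'l}=-G^{ll'}$. So \eqref{eq:chords} becomes
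\[
R(z)=\sum_{m\ge0}\frac{(\xi z)^m}{m!}\sum_{\mathcal D}\Val(\mathcal D),\qquad \xi=\frac{\sigma^2}{2\,q!}\le n^{1-q},
\]
where
\begin{equation}\label{eq:val}
\Val(\mathcal D)=\pm\,n^{\#\text{cycles}}\sum_{(l_u)\in[L]^{2m}}\ \prod_ua_{l_u}\prod_{\text{paths}}G^{ll'}\int_{[0,1]^{2m}}\prod_{\text{matched pairs}}C(u,v)\,d\mathbf t .
\end{equation}
The sign is that of an explicit permutation determined by $\mathcal D$.

Rails are even. Hence $\Val$ is invariant under relabeling the chords and is multiplicative over connected components. By the exponential formula,
\[
V_m=\frac{\xi^m}{m!}\sum_{\mathcal D\text{ connected}}\Val(\mathcal D).
\]
If a connected diagram has $s$ strands, define its \emph{excess} to be $e=(q-1)m+1-s$. Since $\|G^{ll'}\|_1\le n$,
\begin{equation}\label{eq:excess}
\xi^m\|\Val(\mathcal D)\|_1\le T^{2m}n^{1-e}.
\end{equation}

\paragraph{Enumeration.}
Explore a connected diagram as follows. Initially only chord $1$ is discovered. Repeatedly take the first unvisited rail of a discovered chord, in order of discovery, and trace its strand. Trace first from the first end of this rail and then, if the strand has not closed, from its second end. At each step record which of the following holds for the current end:
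\begin{enumerate}
\item It is unmatched.
\item It closes the strand.
\item It is matched to an end of an undiscovered chord. Record which of the $2q$ ends.
\item It is matched to an end of an unvisited rail of a discovered chord. Record which of the at most $2qm$ ends.
\end{enumerate}
There are at most $2qm$ steps. Each of the $qm$ rails is visited exactly once: $s$ of them start a strand, and $m-1$ are reached by steps of type 3. So exactly $e$ steps have type 4, and in particular $e\ge0$. The number of records of excess $e$ is therefore at most $C_0^m(2qm)^e$, where $C_0=(2q+4)^{2q}$. They can be listed by generating all candidate strings and checking each one.

A record determines the diagram up to the labels of the chords other than chord $1$, and it arises from exactly $(m-1)!$ labeled diagrams. Thus $V_m=\frac{\xi^m}{m}\sum_{\text{records}}\Val$.

Let $\tilde V$ be the sum of these terms over $m\le p$ and records of excess at most $e_0$. For large $n$ we have $2qp\le\sqrt n$, so \eqref{eq:excess} gives
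\[
\Big\|\tilde V-\sum_{m\le p}V_m\Big\|_1\le\sum_{m\le p}\sum_{e>e_0}(C_0T^2)^m\,n\Big(\frac{2qm}n\Big)^e\le2pn\,(C_0T^2)^p\,n^{-e_0/2}.
\]
As $p=O(\log n)$, this is at most $\eta/8$ for some $e_0=O(\log2T)$. The number of records that remain is $n^{O(\log2T)}$.

\paragraph{Evaluation.}
The sum in \eqref{eq:val} has $L^{2m}=n^{O(\log2T)}$ terms. The integral vanishes if some matched pair lies at a single endpoint or in two different slots. Otherwise it is the average of a product of signs over the $(2m)!$ orderings of the endpoints.

For a set $U$ of endpoints, let $h(U)$ be the sum over orderings of $U$ of the product of the signs of the matched pairs inside $U$. Conditioning on the last endpoint gives $h(U)=\sum_{v\in U}\pm h(U\setminus v)$, with explicit signs. This recursion computes the integral in time $2^{2m}\poly(m)=\poly(n)$.

Each coefficient of $\tilde V$ is thus a polynomial of degree at most $2p$ in the original exponents of $W$, with rational coefficients that have a common denominator of $\poly(n)$ bits. The claimed bounds on time and bit length follow. \qed

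\end{document}
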